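\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\Hps}{\mathcal{H}^{s,p}_{FIO}(\Rn)}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Endpoint local smoothing in Hardy spaces for FIOs]{Endpoint local smoothing in Hardy spaces for Fourier integral operators}
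\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\veps$ loss in Rozendaal's local smoothing estimate for the wave equation on $\Rn$, with initial data in a Hardy space for Fourier integral operators, can be removed exactly when $p\neq 2(n+1)/(n-1)$. Here $n\geq2$ and $2<p<\infty$. The main step is an $\ell^{p}$-decoupling inequality for the light cone with no $\veps$ loss. As a consequence, the local smoothing conjecture holds at the endpoint Sobolev regularity for all $p>2(n+1)/(n-1)$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the space-time estimate
\begin{equation}\label{eq:main}
\Big(\int_{0}^{1}\|e^{it\sqrt{-\Delta}}f\|_{L^{p}(\Rn)}^{p}\ud t\Big)^{1/p}\leq C\|f\|_{\Hps},
\end{equation}
for $n\geq 2$ and $2<p<\infty$. The spaces $\Hps$ are the Sobolev spaces over the Hardy spaces for Fourier integral operators of Smith \cite{Smith} and Hassell, Portal and Rozendaal \cite{HPR}. Put
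\[
p_{*}:=\frac{2(n+1)}{n-1},\qquad s(p):=\frac{n-1}{2}\Big(\frac12-\frac1p\Big),\qquad d(p):=\max\Big(s(p),2s(p)-\frac1p\Big).
\]
The two terms in the maximum agree at $p=p_{*}$. Using the decoupling theorem of Bourgain and Demeter \cite{BD}, Rozendaal \cite[Theorems 1.1 and 5.3]{R} proved that \eqref{eq:main} is true for $s>d(p)-s(p)$ and false for $s<d(p)-s(p)$. He left open whether the endpoint $s=d(p)-s(p)$ is admissible for any $p$.

\subsection*{Main results}

We settle this question for every $p$.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $p\in(2,\infty)$. There exists a $C>0$ such that
\[
\Big(\int_{0}^{1}\|e^{it\sqrt{-\Delta}}f\|_{L^{p}(\Rn)}^{p}\ud t\Big)^{1/p}\leq C\|f\|_{\HT^{d(p)-s(p),p}_{FIO}(\Rn)}
\]
for all $f\in\HT^{d(p)-s(p),p}_{FIO}(\Rn)$ if and only if $p\neq p_{*}$.
\end{theorem}

Thus \eqref{eq:main} holds precisely when $s\geq d(p)-s(p)$ and $(p,s)\neq(p_{*},0)$. The positive part of Theorem \ref{thm:main} is deduced from Theorem \ref{thm:dec}, which removes the $\veps$ loss from the $\ell^{p}$-decoupling inequality for the cone, in every dimension and for every $p\neq p_{*}$.

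The estimates of \cite{R} have been extended to manifolds \cite{LRSY} and to spaces adapted to $\ell^{q}$-decoupling \cite{HPRY}, again with an $\veps$ loss. Rozendaal and Schippa \cite{RS} recently obtained endpoint estimates from $\Hps$ to $L^{q}$ by bilinear methods, but these require $q>p$. For the parabola in the plane, Du \cite{Du} has proved $\ell^{2}$-decoupling without loss for $p<6$, through a weak type bound at $p=6$. This followed the sharp discrete restriction estimates in \cite{DFGGL,LY}. The standard passage from the parabola to the cone iterates over an unbounded number of scales and loses a constant at each one, so it does not turn Du's result into Theorem \ref{thm:dec} for $n=2$. We do not use these recent results.

\subsection*{Applications}

Since $W^{s+s(p),p}(\Rn)\subseteq\Hps$, Theorem \ref{thm:main} has the following consequence for classical Sobolev spaces.

\begin{corollary}\label{cor:sobolev}
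Let $n\geq2$ and $p_{*}<p<\infty$. Then there exists a $C>0$ such that, for all $f\in W^{2s(p)-1/p,p}(\Rn)$,
\[
\Big(\int_{0}^{1}\|e^{it\sqrt{-\Delta}}f\|_{L^{p}(\Rn)}^{p}\ud t\Big)^{1/p}\leq C\|f\|_{W^{2s(p)-1/p,p}(\Rn)}.
\]
\end{corollary}

Sogge's local smoothing conjecture asserts this for $p\geq 2n/(n-1)$ with $\veps$ additional derivatives. It was proved for $n=2$ by Guth, Wang and Zhang \cite{GWZ}, and OpenAI has announced a proof in all dimensions (see \cite{Wang} for an account). Without the $\veps$, the best result known to us is that of Heo, Nazarov and Seeger \cite{HNS}, which needs $n\geq4$ and $p>2(n-1)/(n-3)$. Corollary \ref{cor:sobolev} enlarges their range and includes $n=2,3$. We do not obtain the Sobolev endpoint for $2n/(n-1)<p\leq p_{*}$, and we do not treat the more general phases in \cite[Theorem 4.4]{R}.

\subsection*{Idea behind the proof of Theorem \ref{thm:main}}

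On both sides of $p_{*}$, we pay the $\veps$ loss of \cite{BD} only over a short range of scales, or in terms which have a power gain to absorb it.

For $p<p_{*}$, a weighted form of refined decoupling \cite{GIOW} bounds a function by a geometric mean of its decoupling norm and its square function, both taken at one fixed angular scale. The oscillating part of that square function has a power gain, as in the high-low method of Guth, Maldague and Wang \cite{GMW}. This closes an induction with a bounded constant.

For $p>p_{*}$ we count the points at which a wave, built from packets of bounded amplitude, reaches a fraction $\alpha$ of its largest possible size. These points form an essentially one-dimensional set, which is also the threshold in the density decomposition of \cite{HNS}. The main new ingredient, Proposition \ref{prop:inc}, says that a wave packet rarely meets two distant points of such a set. So when a time interval is subdivided, the relevant energy can be shared out among the pieces with constant $1$, up to a summable error. This crosses all dyadic scales except the first and last $O(\log(1/\alpha))$. There decoupling costs $\alpha^{-\veps}$, which is harmless because $p>p_{*}$.

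The failure at $p_{*}$ comes from Bourgain's logarithmic lower bound for quadratic Weyl sums \cite{Bourgain}.

\subsection*{Organization}

Sections \ref{sec:hardy} and \ref{sec:cone} prepare the function spaces and the geometry of the cone. Section \ref{sec:inc} proves the incidence estimates, and Section \ref{sec:packets} sets up the wave packet transforms. The positive results are in Section \ref{sec:main}, and the counterexample is in Section \ref{sec:sharp}.

\subsection*{Notation}

The \emph{spectrum} of a function is the support of its Fourier transform. We write $\|\cdot\|_{p}$ for $L^{p}$ norms, $\#Z$ for cardinality, $B(z,\rho)$ for closed Euclidean balls, $\hat\xi=\xi/|\xi|$ and $\lb\xi\rb=(1+|\xi|^{2})^{1/2}$. For a cube $\theta$, $\kappa\theta$ is its concentric dilate. Implicit constants may depend on $n$, $p$, the parameter $\kappa$ of Section \ref{sec:cone}, and fixed cutoffs. An estimate containing an unspecified $\veps$ or $M$ holds for all $\veps,M>0$, with a constant depending on them.

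\section{Hardy spaces for Fourier integral operators}\label{sec:hardy}

\subsection{Definitions}

Let $(\ph_{\nu})_{\nu\in S^{n-1}}$ be the parabolic cutoffs of \cite[Section 2.1]{R}. They vanish unless $|\xi|\geq1/8$ and $|\hat\xi-\nu|\leq2|\xi|^{-1/2}$, and they satisfy $|\partial^{\alpha}\ph_{\nu}(\xi)|\lesssim_{\alpha}|\xi|^{(n-1)/4-|\alpha|/2}$. There is a standard symbol $m$ of order $(n-1)/4$ with
\begin{equation}\label{eq:repro}
m(\xi)\int_{S^{n-1}}\ph_{\nu}(\xi)\ud\nu=1\qquad(|\xi|\geq1/2),
\end{equation}
where $\mathrm{d}\nu$ has mass one. Fix $\ph_{0}\in C^{\infty}_{c}(\Rn)$ equal to $1$ on $B(0,2)$. For $1<p<\infty$, the norm of $\Hps$ is
\[
\|f\|_{\Hps}=\|\ph_{0}(D)\lb D\rb^{s}f\|_{p}+\Big(\int_{S^{n-1}}\|\ph_{\nu}(D)\lb D\rb^{s}f\|_{p}^{p}\ud\nu\Big)^{1/p}.
\]

\subsection{Properties}

By \cite[Proposition 6.6 and Theorem 7.4]{HPR}, the Schwartz class is dense in $\Hps$, and
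\begin{equation}\label{eq:embed}
W^{s+s(p),p}(\Rn)\subseteq\Hps\subseteq W^{s-s(p),p}(\Rn)\qquad(2\leq p<\infty).
\end{equation}
By \cite[Corollary 3.6]{R}, there is a $C>0$ such that
\begin{equation}\label{eq:group}
\|e^{it\sqrt{-\Delta}}f\|_{\Hps}\leq C(1+|t|)^{C}\|f\|_{\Hps}\qquad(t\in\R).
\end{equation}

At the endpoint all frequencies have to be treated together. We therefore need the following variant of one half of \cite[Proposition 4.1]{R}.

\begin{lemma}\label{lem:hardy}
Let $p\in(2,\infty)$ and $s\geq0$. For each $J\geq1$, let $e$ range over a $c2^{-J}$-separated subset of $S^{n-1}$. Let $\psi_{J,e}$ be supported where $|\xi|\geq1$, $|\xi|\eqsim4^{J}$ and $|\hat\xi-e|\lesssim2^{-J}$, and suppose that $|(e\cdot\partial)^{\beta}\partial^{\alpha}\psi_{J,e}|\lesssim_{\alpha,\beta}2^{-J(|\alpha|+2\beta)}$. Then
\[
\Big\|\Big(\sum_{J,e}|\psi_{J,e}(D)f|^{2}\Big)^{\frac12}\Big\|_{p}+\Big(\sum_{J,e}4^{Jp(s+s(p))}\|\psi_{J,e}(D)f\|_{p}^{p}\Big)^{\frac1p}\lesssim\|f\|_{\Hps}.
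\]
\end{lemma}

\begin{proof}
Set $f_{\nu}:=\ph_{\nu}(D)\lb D\rb^{s}f$. The symbols $\tilde\psi_{J,e}:=4^{Js}2^{-J(n-1)/2}\lb\cdot\rb^{-s}m\psi_{J,e}$ obey the same bounds as $\psi_{J,e}$. By \eqref{eq:repro},
\[
4^{Js}\psi_{J,e}(D)f=2^{J(n-1)/2}\int_{E_{J,e}}\tilde\psi_{J,e}(D)f_{\nu}\ud\nu,
\]
where $E_{J,e}$ is a cap of radius $O(2^{-J})$ around $e$. For $r\in\{2,p\}$, H\"older's inequality gives
\[
4^{Jr(s+s(r))}|\psi_{J,e}(D)f|^{r}\lesssim\int_{E_{J,e}}|\tilde\psi_{J,e}(D)f_{\nu}|^{r}\ud\nu.
\]
Hence both terms in the lemma are $\lesssim(\int\|S_{\nu}\|_{p}^{p}\ud\nu)^{1/p}$, where $S_{\nu}^{2}$ is the sum of $|\tilde\psi_{J,e}(D)f_{\nu}|^{2}$ over all $(J,e)$ with $\nu\in E_{J,e}$. This sum has $O(1)$ terms for each $J$. In an orthonormal basis containing $\nu$, each $|\tilde\psi_{J,e}(D)f_{\nu}|$ is dominated by the strong maximal function of a Littlewood--Paley piece of $f_{\nu}$ at frequency $4^{J}$. The Fefferman--Stein and Littlewood--Paley inequalities give $\|S_{\nu}\|_{p}\lesssim\|f_{\nu}\|_{p}$.
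\end{proof}

\section{The light cone}\label{sec:cone}

\subsection{Definitions}

We use null coordinates. Identify $z=(a,b,t)\in\R\times\R^{n-1}\times\R$ with the polynomial
\[
z(\w):=a+b\cdot\w+t|\w|^{2}\qquad(\w\in\R^{n-1}).
\]
We call $t(z):=t$ the time of $z$, and set $\Sigma_{t}:=\Rn\times\{t\}$. Let $\D_{j}$ be the set of dyadic cubes of side $2^{-j}$ in $\R^{n-1}$, let $\D_{j}(\tau)$ consist of those inside $\tau$, and put $Q:=[0,1)^{n-1}$. For $\theta\in\D_{j}$, with center $\w_{\theta}$, define the norm $|z|_{\theta}:=\sup_{\w\in\theta}|z(\w)|$. Its closed balls are denoted by $B_{\theta}(z,\rho)$. For $\w$ in a fixed dilate of $\theta$,
\begin{equation}\label{eq:norm}
|z|_{\theta}\eqsim|z(\w)|+2^{-j}|\nabla z(\w)|+4^{-j}|t(z)|.
\end{equation}
So unit $\theta$-balls are the usual $1\times2^{j}\times\dots\times2^{j}\times4^{j}$ plates, and $|z|_{\theta}\lesssim|z|_{\tau}$ if $\theta\subseteq7\tau$.

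For $\zeta=(\zeta_{0},\zeta',\zeta_{n})$ put $q_{\zeta}(\w):=\zeta_{n}-2\zeta'\cdot\w+\zeta_{0}|\w|^{2}$. For every $\w$ one has $z\cdot\zeta=\zeta_{0}z(\w)+(\zeta'-\zeta_{0}\w)\cdot\nabla z(\w)+t(z)q_{\zeta}(\w)$. Hence the box dual to $B_{\theta}(0,1)$ is
\[
\theta^{*}:=\{\zeta\mid|\zeta_{0}|\leq1,\ |\zeta'-\zeta_{0}\w_{\theta}|\leq2^{-j},\ |q_{\zeta}(\w_{\theta})|\leq4^{-j}\}.
\]
Given $\kappa\geq1$, let
\[
\Gamma_{\theta}=\Gamma_{\theta}^{\kappa}:=\{\rho(1,\w,|\w|^{2}+h)\mid\kappa^{-1}\leq\rho\leq\kappa,\ \w\in\kappa\theta,\ |h|\leq\kappa4^{-j}\}.
\]
Then $\Gamma_{\theta}\subseteq C\theta^{*}$, because for $\zeta=\rho(1,\w,|\w|^{2}+h)$ one has
\begin{equation}\label{eq:coords}
\zeta'-\zeta_{0}\w_{\theta}=\rho(\w-\w_{\theta}),\qquad q_{\zeta}(\w_{\theta})=\rho(|\w-\w_{\theta}|^{2}+h).
\end{equation}
A family $(u_{\theta})_{\theta\in\D_{J}(Q)}$ of functions on $\R^{n+1}$ is \emph{adapted} if each $u_{\theta}$ has spectrum in $\Gamma_{\theta}$. For larger dyadic cubes $\tau\subseteq Q$ we then write $u_{\tau}:=\sum_{\theta\subseteq\tau}u_{\theta}$.

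By \emph{rescaling} a cube $\tau=\w_{0}+2^{-i}Q$ we mean the linear change of variables $z\mapsto z(\w_{0}+2^{-i}\,\cdot)$. It multiplies times by $4^{-i}$. For $\theta=\w_{0}+2^{-i}\theta'$, it turns $|\cdot|_{\theta}$ into $|\cdot|_{\theta'}$ and spectra in $\Gamma_{\theta}^{\kappa}$ into spectra in $\Gamma^{\kappa}_{\theta'}$, with the same $\kappa$.

\subsection{Properties}

After a linear change of variables and a splitting into $O_{\kappa}(1)$ parts, the cone decoupling theorem \cite[Theorem 1.2]{BD} reads as follows.

\begin{theorem}[Bourgain--Demeter]\label{thm:BD}
For every adapted family $(u_{\theta})_{\theta\in\D_{j}(Q)}$ in $L^{p_{*}}(\R^{n+1})$ one has $\|u_{Q}\|_{p_{*}}\lesssim2^{\veps j}(\sum_{\theta}\|u_{\theta}\|_{p_{*}}^{2})^{1/2}$.
\end{theorem}

By H\"older's inequality, and since $|\theta|^{p_{*}/2}=2^{-j(n+1)}$, this implies
\begin{equation}\label{eq:BD}
\Big\|\sum_{\theta\in\D_{j}(Q)}|\theta|u_{\theta}\Big\|_{p_{*}}^{p_{*}}\lesssim2^{\veps j}2^{-j(n+1)}\sum_{\theta\in\D_{j}(Q)}|\theta|\,\|u_{\theta}\|_{p_{*}}^{p_{*}}.
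\end{equation}
We also recall a standard consequence of the reproducing formula. If $u$ has spectrum in $B(0,C/v)$ and $Z\subseteq\R^{n+1}$, then
\begin{equation}\label{eq:sample}
\sum_{z\in Z}|u(z)|^{p_{*}}\lesssim v^{-n-1}\sup_{z}\#(Z\cap B(z,v))\,\|u\|_{p_{*}}^{p_{*}}.
\end{equation}

For $2<p<\infty$ and an adapted family $(u_{\theta})_{\theta\in\D_{J}(Q)}$ in $L^{p}(\R^{n+1})$, put
\[
A_{j}:=4^{js(p)}\Big(\sum_{\tau\in\D_{j}(Q)}\|u_{\tau}\|_{p}^{p}\Big)^{1/p}\qquad(0\leq j\leq J).
\]
The next lemma combines a Whitney decomposition as in \cite{TVV} with the high-frequency orthogonality used in \cite{GMW}. A $3$-adic decomposition of this kind appears in \cite{DFGGL}.

\begin{lemma}\label{lem:whitney}
Let $0\leq k\leq J$, and let $\mu_{\tau}$, $\tau\in\D_{k}(Q)$, be probability measures on $\R^{n+1}$. Then
\[
\sum_{\tau\in\D_{k}(Q)}|u_{\tau}|^{2}*\mu_{\tau}=R+\sum_{j=k+1}^{J}\Phi_{j},\qquad|R|\lesssim\sum_{\tau\in\D_{k}(Q)}\sum_{\theta\in\D_{J}(\tau)}|u_{\theta}|^{2}*\mu_{\tau},
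\]
where $\Phi_{j}$ has spectrum in $\{2^{-j}\lesssim|\zeta|\lesssim1\}$ and $\|\Phi_{j}\|_{p/2}\lesssim2^{-cj}A_{j}^{2}$ for some $c=c(p)>0$.
\end{lemma}

\begin{proof}
Call $\sigma,\sigma'\in\D_{j}$ close if their $\ell^{\infty}$ distance is at most $\kappa2^{-j}$. Parents of close cubes are close. Let $\Phi_{j}$ be the sum of $(u_{\sigma}\overline{u_{\sigma'}})*\mu_{\tau}$ over all $\tau$ and all $\sigma,\sigma'\in\D_{j}(\tau)$ which are not close but have close parents. The remainder $R$ is the corresponding sum over close pairs in $\D_{J}(\tau)$, and it satisfies the stated bound.

A term of $\Phi_{j}$ has spectrum in $\Gamma_{\sigma}-\Gamma_{\sigma'}\subseteq C\sigma^{*}\cap\{|\zeta|\gtrsim2^{-j}\}$. Choose a multiplier $\pi_{\sigma}$ which equals $1$ on this set, is supported in a set of the same form, and has a kernel of $L^{1}$ norm $O(1)$. If $\pi_{\sigma}(\zeta)\neq0$, then $|q_{\zeta}|\lesssim4^{-j}\lesssim2^{-j}|\zeta|$ on $\sigma$. By the sublevel set estimate for quadratic polynomials, for fixed $\zeta$ this happens for a proportion $O(2^{-j/2})$ of the $N:=2^{j(n-1)}$ cubes $\sigma$.

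Consider the map $(G_{\sigma,\sigma'})\mapsto\sum\pi_{\sigma}(D)G_{\sigma,\sigma'}$ from $\ell^{r}(L^{r})$ to $L^{r}$. Its norm is $O(N^{1-1/r})$ for $r=1,\infty$, and $O(2^{-j/4}N^{1/2})$ for $r=2$ by Plancherel's theorem. Interpolating to $r=p/2$, we get
\[
\|\Phi_{j}\|_{p/2}\lesssim2^{-cj}N^{1-2/p}\Big(\sum_{\sigma}\|u_{\sigma}\|_{p}^{p}\Big)^{2/p}=2^{-cj}A_{j}^{2}.\qedhere
\]
\end{proof}

\section{Incidence estimates}\label{sec:inc}

We first estimate how many plates are needed to cover a set in many directions. The proof follows the method of \cite{GGGHMW}, which combines a high-low decomposition with cone decoupling to study restricted projections in $\R^{3}$.

\begin{lemma}\label{lem:cover}
Let $Z\subseteq\R^{n+1}$ be finite, and suppose that
\[
\#(Z\cap B(z,\rho))\leq\mu\rho\max(1,2^{-j}\rho)^{n-1}\qquad(z\in\R^{n+1},\ 1\leq\rho\leq4^{j}).
\]
For each $\theta\in\D_{j}(Q)$, let $E_{\theta}$ be covered by at most $V$ unit $\theta$-balls. Then
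\[
\sum_{z\in Z}\Big(\sum_{\theta}|\theta|\ind_{E_{\theta}}(z)\Big)^{p_{*}}\lesssim2^{\veps j}\mu V.
\]
\end{lemma}

\begin{proof}
Put $R:=4^{j}$. Summing band-limited bumps over a maximal subset of $E_{\theta}$ which is $3$-separated for $|\cdot|_{\theta}$, we find $g_{\theta}\geq\ind_{E_{\theta}}$ with spectrum in $\theta^{*}$ such that
\begin{equation}\label{eq:gtheta}
\|g_{\theta}\|_{\infty}\lesssim1,\qquad\|g_{\theta}\|_{2}^{2}\lesssim VR\,2^{j(n-1)}.
\end{equation}
Use smooth dyadic cutoffs to split $g_{\theta}$ into pieces $g_{\theta}^{s,u}$ on whose spectra
\[
|\zeta_{0}|\eqsim1/s,\qquad|\zeta'-\zeta_{0}\w_{\theta}|\eqsim1/u.
\]
Here $s\in[1,R]$ is a power of $4$ and $u\in[2^{j},(Rs)^{1/2}]$ is a power of $2$. The first lower bound is omitted if $s=R$, and the second if $u=(Rs)^{1/2}$. The pieces still satisfy \eqref{eq:gtheta}. There are $O((1+j)^{2})$ pairs $(s,u)$, so we may fix one and estimate $h:=\sum_{\theta}|\theta|g_{\theta}^{s,u}$.

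Let $v:=\min(s,u)$ and $2^{-i}:=v/u$, so that $0\leq i\leq j$. For $\tau\in\D_{i}(Q)$, let $h_{\tau}$ be the average of $g_{\theta}^{s,u}$ over $\theta\in\D_{j}(\tau)$. We claim that a given $\zeta$ lies in the spectrum of a proportion $O(u^{2}/(vR))$ of these pieces. If $u=(Rs)^{1/2}$ this is trivial. Otherwise, the relevant centers satisfy $|q_{\zeta}(\w_{\theta})|\leq1/R$ and $|\partial_{l}q_{\zeta}(\w_{\theta})|\gtrsim1/u$ for some $l$. On a line parallel to the $l$-th axis, these conditions define at most two intervals, of length $O(u/R)$. Since $u/R\geq2^{-j}$ and $\tau$ has side $v/u$, the claim follows. By Plancherel's theorem and \eqref{eq:gtheta},
\[
\|h_{\tau}\|_{p_{*}}^{p_{*}}\lesssim\|h_{\tau}\|_{2}^{2}\lesssim u^{2}v^{-1}2^{j(n-1)}V.
\]

If $u>s$, then $s<R$, and \eqref{eq:coords} shows that $h_{\tau}$ has spectrum in $\pm s^{-1}\Gamma_{\tau}^{\kappa}$ for a fixed $\kappa$. We then apply \eqref{eq:BD} for each sign. If $u\leq s$, then $i=0$ and $h=h_{Q}$. In both cases
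\[
\|h\|_{p_{*}}^{p_{*}}\lesssim2^{\veps j}(v/u)^{n+1}u^{2}v^{-1}2^{j(n-1)}V=2^{\veps j}v^{n}(2^{j}/u)^{n-1}V.
\]
The spectrum of $h$ lies in $B(0,C/v)$, and $u\geq\max(2^{j},v)$. So \eqref{eq:sample} concludes the proof.
\end{proof}

We now show that few plates join distant points of a one-dimensional set. For $n=2$ this is a tangency problem of the type studied by Wolff \cite{Wolff}; see \cite{MO} for a power gain in the case of well-spaced circles. Lemma \ref{lem:cover} cannot detect plates with only two points. The remedy is to thicken the plates. This widens the range of directions that a plate represents, so that a thick plate collects the distant points of many thin ones.

\begin{proposition}\label{prop:inc}
There exist $C_{0},\delta>0$, depending only on $n$, with the following property. Let $\tau\in\D_{i}$, $l\geq0$, $j=i+l$ and $H\geq1$. Let $Z\subseteq\R^{n+1}$ be finite, with
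\[
\#(Z\cap B_{\tau}(z,\rho))\leq H\rho\qquad(z\in\R^{n+1},\ 1\leq\rho\leq4^{l}).
\]
For $\theta\in\D_{j}(\tau)$, let $X_{\theta}$ consist of all $w$ such that $B_{\theta}(w,H)$ contains points $z,z'\in Z$ with $|t(z)-t(z')|\geq4^{j}/H$. Then, for all $t\in\R$,
\[
\sum_{\theta\in\D_{j}(\tau)}|\theta|^{2}\,|X_{\theta}\cap\Sigma_{t}|\leq C_{0}H^{C_{0}}2^{-\delta l}|\tau|\,\#Z.
\]
\end{proposition}

\begin{proof}
By rescaling we may take $\tau=Q$. Since $|\theta|\,|B_{\theta}(z,H)\cap\Sigma_{t}|\lesssim H^{n}$, we may also suppose that $r:=4^{l}$ is large. Let $s_{0}$ be the least power of $4$ with $s_{0}\geq r^{1/(32n)}$.

\emph{Choice of the thickness.} For $z\in Z$, let $s_{z}$ maximize $s^{-3/4}\#(Z\cap B(z,s))$ among the powers of $4$ in $[s_{0},r^{1/2}]$. Let $\Theta_{z}$ be the maximum, rounded up to a power of $2$. Then $s_{0}^{-1}\leq\Theta_{z}\lesssim Hr$, so $(s_{z},\Theta_{z})$ takes $O(l(l+\log H))$ values. Fix such a value $(s,\Theta)$, and put $Z_{\Theta}:=\{z\in Z\mid\Theta_{z}\leq\Theta\}$. Let $\mathcal{B}$ be the set of $(z,\theta)\in Z_{\Theta}\times\D_{l}(Q)$ that have a \emph{partner}, meaning a point $z'\in Z$ with
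\[
(s_{z'},\Theta_{z'})=(s,\Theta),\qquad|z-z'|_{\theta}\leq2H,\qquad|t(z)-t(z')|\geq r/H.
\]
Write $\#\mathcal{B}=b\,2^{l(n-1)}\#Z$. The two points in the definition of $X_{\theta}$ can be ordered so that $\Theta_{z}\leq\Theta_{z'}$. It therefore suffices to prove $b\lesssim H^{C}r^{-c}$, and we may assume $b>0$.

\emph{Thick plates contain many points.} Let $4^{l'}:=r/s$. Call $(z,\sigma)\in Z_{\Theta}\times\D_{l'}(Q)$ rich if $(z,\theta)\in\mathcal{B}$ for at least a proportion $b/2$ of the $s^{(n-1)/2}$ cubes $\theta\in\D_{l}(\sigma)$. There are at least $\frac{b}{2}2^{l'(n-1)}\#Z$ rich pairs.

Fix a rich pair, and choose a partner for each such $\theta$. Suppose that the partners $z_{1}'$ and $z_{2}'$ for $\theta_{1}$ and $\theta_{2}$ satisfy $|z_{1}'-z_{2}'|\leq2s$. Since $s\leq2^{l}$, \eqref{eq:norm} gives $|\nabla(z-z_{1}')|\lesssim H2^{l}$ at both $\w_{\theta_{1}}$ and $\w_{\theta_{2}}$. These two gradients differ by $2t(z-z_{1}')(\w_{\theta_{1}}-\w_{\theta_{2}})$, so $|\w_{\theta_{1}}-\w_{\theta_{2}}|\lesssim H^{2}2^{-l}$. Hence there are $\gtrsim bH^{-2n}s^{(n-1)/2}$ partners $z'$ for which the balls $B(z',s)$ are disjoint. Each ball contains at least $\Theta s^{3/4}/2$ points of $Z$, and lies in $B_{\sigma}(z,CHs)$ by \eqref{eq:norm}. Thus
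\[
\#(Z\cap B_{\sigma}(z,CHs))\gtrsim bH^{-2n}\Lambda,\qquad\text{where }\Lambda:=\Theta s^{3/4}s^{(n-1)/2}.
\]
It follows that $E_{\sigma}:=\{z\mid(z,\sigma)\text{ is rich}\}$ can be covered by $O(H^{3n+1}\#Z/(b\Lambda))$ $\sigma$-balls of radius $s$.

Apply Lemma \ref{lem:cover} at level $l'$ to $s^{-1}Z_{\Theta}$ and the sets $s^{-1}E_{\sigma}$. We may take $\mu=\sup_{s\leq\rho\leq r}\mu_{\rho}$, where
\[
\mu_{\rho}:=\frac{s}{\rho}\min\Big(1,\frac{(rs)^{1/2}}{\rho}\Big)^{n-1}N_{\rho},\qquad N_{\rho}:=\sup_{z}\#(Z_{\Theta}\cap B(z,\rho)).
\]
By H\"older's inequality, the left-hand side in that lemma is at least $(b/2)^{p_{*}}\#Z$. Therefore
\begin{equation}\label{eq:b}
b^{p_{*}+1}\lesssim r^{\veps}H^{3n+1}\mu/\Lambda.
\end{equation}

\emph{The gain.} For $s\leq\rho\leq r^{1/2}$, the definition of $Z_{\Theta}$ gives $N_{\rho}\lesssim\Theta\rho^{3/4}$. So $\mu_{\rho}/\Lambda\lesssim s^{-(n-1)/2}\leq s_{0}^{-1/2}$. Now let $\rho=xr^{1/2}\leq r$ with $x\geq1$. The hypothesis gives $N_{\rho}\lesssim H\rho\leq Hs_{0}\Theta\rho$, and covering by balls of radius $r^{1/2}$ gives $N_{\rho}\lesssim x^{n+1}\Theta r^{3/8}$. Since $\min(s^{-1/2},x^{-1})\leq s^{-1/4}x^{-1/2}$,
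\begin{align*}
\frac{\mu_{\rho}}{\Lambda}=\frac{N_{\rho}}{\Theta\rho}\,s^{1/4}\min(s^{-1/2},x^{-1})^{n-1}&\lesssim x^{-1/2}\min(Hs_{0},r^{-1/8}x^{n})\\
&\leq Hs_{0}\,r^{-1/(16n)}.
\end{align*}
In the last step we bounded the minimum by the geometric mean with weights $1-\frac1{2n}$ and $\frac1{2n}$. Altogether $\mu/\Lambda\lesssim Hr^{-1/(64n)}$, and \eqref{eq:b} completes the proof.
\end{proof}

\section{Wave packets}\label{sec:packets}

\subsection{Definitions}

For $\xi=(\xi_{0},\xi')\in(0,\infty)\times\R^{n-1}$, let $\phi(\xi):=|\xi'|^{2}/\xi_{0}$. Fix $\chi_{0},\chi\in C^{\infty}_{c}(0,\infty)$ with values in $[0,1]$, such that $\chi_{0}=1$ on $[\kappa^{-1},\kappa]$ and $\chi=1$ on the support of $\chi_{0}$. Let $\gamma_{\theta}$ be translates and dilates of a single smooth real function, with $\gamma_{\theta}$ supported in the interior of $3\theta$ and $\sum_{\theta\in\D_{j}}\gamma_{\theta}^{2}=1$. Put $m_{\theta}(\xi):=\chi(\xi_{0})\gamma_{\theta}(\xi'/\xi_{0})$ and
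\[
W_{\theta}f(y,t):=|\theta|^{-1}m_{\theta}(D)e^{it\phi(D)}f(y)\qquad(f\in L^{2}(\Rn)).
\]
Let $P$ be the Fourier multiplier with symbol $\chi_{0}(\xi_{0})\gamma_{Q}(\xi'/\xi_{0})$.

Let $\Omega_{j,t}:=\D_{j}\times\Sigma_{t}$, with the measure $|\theta|^{2}\mathrm{d}y$ on $\{\theta\}\times\Sigma_{t}$, and set $W_{j,t}f(\theta,z):=W_{\theta}f(z)$. Then $W_{j,t}:L^{2}(\Rn)\to L^{2}(\Omega_{j,t})$ is a contraction. Its adjoint satisfies
\begin{equation}\label{eq:WW}
W_{j,t}^{*}G=\sum_{\theta\in\D_{j}}|\theta|\,m_{\theta}(D)e^{-it\phi(D)}G_{\theta},\qquad PW_{j,t}^{*}W_{j,t}=W_{j,t}^{*}W_{j,t}P=P,
\end{equation}
where $G_{\theta}:=G(\theta,\cdot)$. For $\tau\in\D_{i}$ with $i\leq j$, $Y\subseteq\R^{n+1}$ and $L\geq1$, let
\[
N(\tau,Y,L):=\{(\theta,w)\in\Omega_{j,t}\mid\theta\subseteq7\tau,\ |w-z|_{\theta}\leq L\text{ for some }z\in Y\}.
\]
These are the packets with direction near $\tau$ that pass near $Y$. The values of $j$ and $t$ will be clear from the context. For a single point $z$, the measure of $N(\tau,z,L)$ is $O(L^{n}|\tau|)$.

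Finally, fix a top level $J$. For $j\leq J$ and a function $G$ on $\Omega_{j,t}$, let $[G]$ be the least number such that $\|G\|_{\infty}\leq[G]$ and
\[
|\theta|\int_{B_{\theta}(w,\rho)\cap\Sigma_{t}}|G_{\theta}|^{2}\leq[G]^{2}\rho\qquad((\theta,w)\in\Omega_{j,t},\ 1\leq\rho\leq2^{J-j}).
\]
For $j=J$ one has $[G]\eqsim\|G\|_{\infty}$.

\subsection{Properties}

In part (2) of the next lemma, it is essential that the main term has constant $1$.

\begin{lemma}\label{lem:packets}
Let $0\leq i\leq j\leq J$ and $G\in L^{2}\cap L^{\infty}(\Omega_{j,t_{0}})$. Let $f$ be either $W_{j,t_{0}}^{*}G$ or $PW_{j,t_{0}}^{*}G$, and put $T:=[t_{0}-4^{j},t_{0}+4^{j}]$. The following hold for $\tau\in\D_{i}$, $t\in T$ and $L\geq1$.
\begin{enumerate}
\item For $z\in\Sigma_{t}$ one has $|W_{\tau}f(z)|\lesssim\|G\|_{\infty}$ and
\[
|W_{\tau}f(z)|\lesssim|\tau|^{-1/2}\|G\|_{L^{2}(N(\tau,z,L))}+L^{-M}\|G\|_{\infty}.
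\]
\item Let $E\subseteq\Omega_{i,t}$ and $E'\subseteq\Omega_{j,t_{0}}$ be such that $G$ vanishes on $N(\sigma,z,L)\setminus E'$ for all $(\sigma,z)\in E$. Then
\[
\|W_{i,t}f\|_{L^{2}(E)}\leq\|G\|_{L^{2}(E')}+C_{M}L^{-M}\|G\|_{\infty}|E|^{1/2}.
\]
\item For every $1$-separated set $Z\subseteq\Rn\times T$,
\[
4^{-i}\int_{T}\|W_{i,t}f\|_{p_{*}}^{p_{*}}\ud t\lesssim2^{\veps(j-i)}\|G\|_{p_{*}}^{p_{*}},\qquad\sum_{z\in Z}|W_{Q}f(z)|^{p_{*}}\lesssim2^{\veps j}\|G\|_{p_{*}}^{p_{*}}.
\]
\item For $z\in\R^{n+1}$ and $1\leq\rho\leq2^{J-i}$,
\[
\|G\|_{L^{2}(N(\tau,B_{\tau}(z,\rho),L))}^{2}\lesssim L^{n}\rho\,|\tau|\,[G]^{2},\qquad[W_{i,t}f]\lesssim2^{\veps(J-i)}[G].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $m_{\tau}m_{\theta}=0$ unless $\theta\subseteq7\tau$, we have
\[
W_{\tau}f=\sum_{\theta\subseteq7\tau}\frac{|\theta|}{|\tau|}v_{\theta},\qquad v_{\theta}(z):=\int_{\Sigma_{t_{0}}}K_{\tau,\theta}(z-w)G_{\theta}(w)\ud w,
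\]
where $K_{\tau,\theta}(\cdot,t)$ is the kernel of $m_{\tau}(D)m_{\theta}(D)e^{it\phi(D)}$, possibly composed with $P$. Under the substitution $\xi=\rho(1,\w_{\theta}+2^{-j}v)$, the phase of $K_{\tau,\theta}(z)$ becomes $\rho z(\w_{\theta})+2^{-j}\nabla z(\w_{\theta})\cdot\rho v+4^{-j}t(z)\rho|v|^{2}$. Integration by parts in the variables $(\rho,\rho v)$ yields
\begin{equation}\label{eq:kernel}
|K_{\tau,\theta}(z)|\lesssim|\theta|\,(1+4^{-j}|t(z)|)^{2M}(1+|z|_{\theta})^{-M}.
\end{equation}
The same bound holds without the factor $m_{\tau}(D)$.

(1): This follows from \eqref{eq:kernel}, using Cauchy--Schwarz on $N(\tau,z,L)$.

(2): Split $G=\ind_{E'}G+\ind_{(E')^{c}}G$. For the first part use that $W_{i,t}$, $P$ and $W_{j,t_{0}}^{*}$ are contractions. For the second use (1).

(3): Multiply by $g(4^{-j}(t-t_{0}))$, where $g$ is a band-limited Schwartz function with $|g|\geq1$ on $[-1,1]$. After this, $v_{\theta}$ has spectrum in $\Gamma_{\theta}^{\kappa'}$ for a fixed $\kappa'$, and $\|v_{\theta}\|_{p_{*}}^{p_{*}}\lesssim4^{j}\|G_{\theta}\|_{p_{*}}^{p_{*}}$ by \eqref{eq:kernel}. Rescale \eqref{eq:BD} to each cube of $\D_{i}$ in $7\tau$, and note that $2^{-(j-i)(n+1)}=4^{i-j}|\theta|/|\tau|$. This gives
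\[
4^{-i}|\tau|^{2}\|g(4^{-j}(t-t_{0}))W_{\tau}f\|_{p_{*}}^{p_{*}}\lesssim2^{\veps(j-i)}\sum_{\theta\subseteq7\tau}|\theta|^{2}\|G_{\theta}\|_{p_{*}}^{p_{*}}.
\]
Sum over $\tau$ for the first estimate. For the second, take $\tau=Q$ and use \eqref{eq:sample}.

(4): Use the coordinates $w\mapsto(w(\w_{\theta}),2^{-j}\nabla w(\w_{\theta}))$ on $\Sigma_{t_{0}}$. In them $|\theta|\mathrm{d}y$ is Lebesgue measure, and the $\theta$-distance is comparable to the Euclidean one. By \eqref{eq:norm}, the $\theta$-section of $N(\tau,B_{\tau}(z,\rho),L)$ lies in a box with one side $O(\rho+L)$ and $n-1$ sides $O(2^{i-j}\rho+L)$. This box is covered by $O(L^{n}\rho/\rho')$ $\theta$-balls of radius $\rho':=\max(1,2^{i-j}\rho)\leq2^{J-j}$, which proves the first estimate. For the second, bound the supremum by (1). Then apply (2) and the first estimate to $E=\{\tau\}\times(B_{\tau}(z,\rho)\cap\Sigma_{t})$, with $L=\rho^{\veps/n}$ and $M$ large, noting that $|E|\lesssim\rho^{n}|\tau|$.
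\end{proof}

\begin{corollary}\label{cor:peaks}
In Lemma \ref{lem:packets}, let $Z\subseteq\Rn\times T$ be $1$-separated, with $|W_{Q}f|\geq\alpha>0$ on $Z$. If $L\geq C_{1}\|G\|_{\infty}/\alpha$ for a suitable constant $C_{1}$, then
\[
\alpha^{p_{*}}\#Z\lesssim2^{\veps j}\|G\|_{\infty}^{p_{*}-2}\|G\|_{L^{2}(N(Q,Z,L))}^{2}.
\]
\end{corollary}

\begin{proof}
By (1) with $M=1$, the part of $G$ outside $N(Q,Z,L)$ contributes at most $\alpha/2$ on $Z$. Apply (3) to the remaining part.
\end{proof}

\section{Main results}\label{sec:main}

We first prove the following decoupling inequality, and then deduce the positive part of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:dec}
Let $p\in(2,\infty)\setminus\{p_{*}\}$ and $\kappa\geq1$. Then there exists a $C>0$ such that, for all $J\geq0$ and every adapted family $(u_{\theta})_{\theta\in\D_{J}(Q)}$ in $L^{p}(\R^{n+1})$,
\[
\Big\|\sum_{\theta}u_{\theta}\Big\|_{p}\leq C\,4^{Jd(p)}\Big(\sum_{\theta}\|u_{\theta}\|_{p}^{p}\Big)^{1/p}.
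\]
\end{theorem}

\subsection{Decoupling below the critical exponent}

We need a weighted version of the refined decoupling inequality of \cite{GIOW}. It is proved by the same induction on scales.

\begin{lemma}\label{lem:weighted}
Let $(u_{\theta})_{\theta\in\D_{k}(Q)}$ be an adapted family in $L^{p_{*}}$, and omit from all sums the cubes with $u_{\theta}=0$. Let $v_{\theta}>0$ satisfy $v_{\theta}(z+z')\leq(1+|z'|_{\theta})^{n+2}v_{\theta}(z)$. Then
\[
\int|u_{Q}|^{p_{*}}\Big(\sum_{\theta}v_{\theta}\Big)^{1-p_{*}/2}\lesssim2^{\veps k}\sum_{\theta}\int|u_{\theta}|^{p_{*}}v_{\theta}^{1-p_{*}/2}.
\]
\end{lemma}

\begin{proof}
Fix an integer $l\geq1$, and replace $v_{\theta}(z)$ by $\sup_{w}v_{\theta}(w)(1+4^{-l}|z-w|_{\theta})^{-n-2}$. This changes $v_{\theta}$ by a factor of at most $4^{l(n+2)}$. The sums $v_{\tau}:=\sum_{\theta\subseteq\tau}v_{\theta}$ now satisfy
\begin{equation}\label{eq:slow}
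v_{\tau}(z+z')\leq(1+4^{-l}|z'|_{\tau})^{n+2}v_{\tau}(z).
\end{equation}
We claim that, for $\tau\in\D_{i}(Q)$ and $i\leq i'\leq\min(i+l,k)$,
\begin{equation}\label{eq:step}
\int|u_{\tau}|^{p_{*}}v_{\tau}^{1-p_{*}/2}\leq C_{\veps}2^{\veps l}\sum_{\sigma\in\D_{i'}(\tau)}\int|u_{\sigma}|^{p_{*}}v_{\sigma}^{1-p_{*}/2},
\end{equation}
with $C_{\veps}$ independent of $l$. Rescale so that $\tau=Q$. Let $\psi_{w}(z):=\psi(4^{-l}(z-w))$, where $\psi\neq0$ is a Schwartz function with spectrum in a small ball around $0$. Then $\psi_{w}u_{\sigma}$ has spectrum in $\Gamma_{\sigma}^{2\kappa}$. Theorem \ref{thm:BD} and H\"older's inequality give
\[
\|\psi_{w}u_{Q}\|_{p_{*}}^{p_{*}}\,v_{Q}(w)^{1-p_{*}/2}\lesssim2^{\veps l}\sum_{\sigma}\|\psi_{w}u_{\sigma}\|_{p_{*}}^{p_{*}}\,v_{\sigma}(w)^{1-p_{*}/2}.
\]
Integrating in $w$ and using \eqref{eq:slow} proves \eqref{eq:step}. Now choose $l$ with $C_{\veps}\leq2^{\veps l}$, and iterate \eqref{eq:step} $\lceil k/l\rceil$ times.
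\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec} for $p<p_{*}$]
Here $d(p)=s(p)$, so we must prove $A_{0}\lesssim A_{J}$. Fix $J_{1}$, and let $\mathbf{D}<\infty$ be the least constant with $A_{0}\leq\mathbf{D}A_{J}$ for all $J\leq J_{1}$ and all adapted families. Let $k$ be a large constant. For $J\leq k$, the triangle inequality gives $A_{0}\leq C_{k}A_{J}$. So let $k<J\leq J_{1}$, and normalize $A_{J}=1$. By rescaling, $A_{j}\leq\mathbf{D}$ for all $j\leq J$.

For $\tau\in\D_{k}(Q)$, let $\mu_{\tau}$ be the probability measure with density proportional to $(1+|z|_{\tau})^{-n-2}$. Put $g_{\tau}:=|u_{\tau}|^{2}*\mu_{\tau}$ and $g:=\sum_{\tau}g_{\tau}$. Since $u_{\tau}$ has spectrum in $C\tau^{*}$, we have $|u_{\tau}|^{2}\lesssim g_{\tau}$. Apply Lemma \ref{lem:weighted} with $v_{\tau}=g_{\tau}^{\beta}$, where $\beta:=(p_{*}-p)/(p_{*}-2)\in(0,1)$. Because $\sum_{\tau}v_{\tau}\leq2^{k(n-1)(1-\beta)}g^{\beta}$, we obtain
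\[
\int|u_{Q}|^{p_{*}}g^{-(p_{*}-p)/2}\lesssim2^{\veps k}2^{k(n-1)(p/2-1)}\sum_{\tau}\int g_{\tau}^{p/2}\leq2^{\veps k}A_{k}^{p}.
\]
Lemma \ref{lem:whitney} and H\"older's inequality give $\|g\|_{p/2}\lesssim1+2^{-ck}\mathbf{D}^{2}$. With $\vartheta:=p/p_{*}$, another application of H\"older's inequality yields
\[
A_{0}\leq\Big(\int|u_{Q}|^{p_{*}}g^{-\frac{p_{*}-p}{2}}\Big)^{\frac{1}{p_{*}}}\|g\|_{p/2}^{\frac{1-\vartheta}{2}}\leq C_{\veps}2^{\veps k}\mathbf{D}^{\vartheta}(1+2^{-ck}\mathbf{D}^{2})^{\frac{1-\vartheta}{2}}.
\]
Take $\veps=c(1-\vartheta)/4$, and then take $k$ large, independently of $J_{1}$. If $\mathbf{D}\geq2^{ck/2}$, the right-hand side is at most $\mathbf{D}/2$. Hence $\mathbf{D}\leq\max(C_{k},2^{ck/2})$.
\end{proof}

\subsection{Decoupling above the critical exponent}

The heart of the matter is a bound for large values which is uniform in $J$.

\begin{proposition}\label{prop:level}
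Let $p>p_{*}$, $J\geq0$ and $\alpha>0$, and let $G\in L^{2}(\Omega_{J,0})$ satisfy $\|G\|_{\infty}\leq1$. Let $Z\subseteq\Rn\times[0,4^{J}]$ be a finite $1$-separated set on which $|W_{Q}PW_{J,0}^{*}G|\geq\alpha$. Then $\#Z\lesssim\alpha^{-p}\|G\|_{p_{*}}^{p_{*}}$.
\end{proposition}

The proof uses a small constant $\eta=\eta(n)>0$ and a large constant $K$, chosen in this order. The constants which $K$ has to absorb do not depend on $K$. Let $k$ be an integer with $K\leq k\leq J/4$, and define
\[
j_{0}:=J-k,\qquad\lambda_{\nu}:=\min(j_{\nu},J-j_{\nu}),\qquad j_{\nu+1}:=j_{\nu}-\lceil\eta\lambda_{\nu}\rceil,\qquad L_{\nu}:=2^{\eta\lambda_{\nu}}.
\]
Let $\nu_{1}$ be the first index with $j_{\nu_{1}}\leq J/2$, and stop at the first index $\nu_{2}$ with $j_{\nu_{2}}\leq k$. Then $0<\nu_{1}<\nu_{2}$ and $j_{\nu_{2}}\geq k/2$. For $\nu<\nu_{2}$ one has $\lambda_{\nu}\geq k$, and each value occurs at most twice. Hence
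\begin{equation}\label{eq:sumL}
\sum_{\nu<\nu_{2}}L_{\nu}^{-1}\lesssim2^{-\eta k}.
\end{equation}

Given $t_{0}\in\R$, let $\I_{\nu}$ be the partition of $[t_{0},t_{0}+4^{j_{0}})$ into intervals of length $4^{j_{\nu}}$. Each $I\in\I_{\nu}$ has at most $4L_{\nu}^{2}$ children in $\I_{\nu+1}$. For every $\nu<\nu_{2}$, delete the final proportion $1/L_{\nu}$ of each interval of $\I_{\nu+1}$, and let $\Ca=\Ca(t_{0})$ be what remains. By \eqref{eq:sumL}, $|\Ca|\geq\frac124^{j_{0}}$. Moreover,
\begin{equation}\label{eq:gap}
|t-t'|\geq4^{j_{\nu}}/(4L_{\nu}^{3})\quad\text{if }t,t'\in\Ca\text{ lie in different children of some }I\in\I_{\nu}.
\end{equation}

The first lemma crosses the upper half of the scales, by distributing the wave packets among the children at each step. Repeated pruning of wave packets, by amplitude rather than by location, is also used in \cite{GMW,Du}.

\begin{lemma}\label{lem:upper}
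Let $f\in L^{2}(\Rn)$ satisfy $[W_{j_{0},t_{0}}f]\leq2^{\eta k}$. Then there are functions $f_{I}$, $I\in\I_{\nu_{1}}$, with $\sum_{I}\|f_{I}\|_{2}^{2}\leq2\|f\|_{2}^{2}$ and the following property. If $t(z)\in I\cap\Ca$ and $\tau\in\D_{i}$, then
\begin{align}
|W_{\tau}P(f-f_{I})(z)|&\lesssim2^{-\eta k}&&\text{for }0\leq i\leq J/4,\label{eq:close}\\
|W_{\tau}Pf_{I}(z)|&\lesssim2^{\eta J}&&\text{for }0\leq i\leq j_{\nu_{1}}.\label{eq:crude}
\end{align}
\end{lemma}

\begin{proof}
Let $t_{I}$ be the left endpoint of $I$. Starting from $f$, we construct $f_{I}$ for $I\in\I_{\nu}$ and $\nu\leq\nu_{1}$ such that
\begin{equation}\label{eq:invariant}
[W_{j_{\nu},t_{I}}f_{I}]\leq2^{\eta(J-j_{\nu})}.
\end{equation}
This implies \eqref{eq:crude}, by \eqref{eq:WW} and Lemma \ref{lem:packets}(1).

Suppose that $f_{I}$ is given, with $I\in\I_{\nu}$ and $\nu<\nu_{1}$. Write $j=j_{\nu}$, $\lambda=\lambda_{\nu}=J-j$, $L=L_{\nu}$ and $G=W_{j,t_{I}}f_{I}$, so that $[G]\leq L$. Put $l:=\lfloor\lambda/2\rfloor$ and $i:=j-l$. Then $i\geq J/4$ and $4^{l}\leq2^{J-i}$.

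\emph{Selection.} For each child $I'$ separately, select pairs $(\tau,z)$ with $\tau\in\D_{i}$ and $t(z)\in I'\cap\Ca$, one at a time. A pair may be selected if the integral of $|G|^{2}$ over the part of $N(\tau,z,L)$ not covered by the sets of the earlier pairs is at least $L^{-4}|\tau|$. The process stops because $G\in L^{2}$. Let $E_{I'}$ be the union of the selected sets $N(\tau,z,L)$, and define
\[
f_{I'}:=W_{j,t_{I}}^{*}(\ind_{E_{I'}}G).
\]
Since $(1+\eta)\lambda\leq J-j_{\nu+1}\leq2\lambda$, Lemma \ref{lem:packets}(4) with $\veps=\eta^{2}/4$ gives $[W_{j_{\nu+1},t_{I'}}f_{I'}]\lesssim2^{\eta^{2}\lambda/2}L$. For large $K$ this proves \eqref{eq:invariant} for $I'$.

\emph{The error.} If $t(z)\in I'\cap\Ca$ and $\tau\in\D_{i}$, then the integral of $|G|^{2}$ over $N(\tau,z,L)\setminus E_{I'}$ is less than $L^{-4}|\tau|$. By summation, the same holds for larger cubes $\tau$, up to a factor $7^{n-1}$. Now $P(f_{I}-f_{I'})=PW_{j,t_{I}}^{*}(\ind_{E_{I'}^{c}}G)$, so Lemma \ref{lem:packets}(1) yields
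\begin{equation}\label{eq:onestep}
|W_{\tau}P(f_{I}-f_{I'})(z)|\lesssim L^{-2}
\end{equation}
for all these $z$ and $\tau$.

\emph{The energy.} For $\tau\in\D_{i}$, let $Z_{\tau}$ consist of all $z$ such that a pair $(\tau',z)$ with $\tau'\subseteq7\tau$ was selected for some child. For a fixed child, the selected pairs account for disjoint parts of $\|G\|_{2}^{2}$, each of size at least $L^{-4}|\tau|$. There are at most $4L^{2}$ children. Using Lemma \ref{lem:packets}(4) for the second estimate, we get
\[
\sum_{\tau\in\D_{i}}|\tau|\,\#Z_{\tau}\lesssim L^{6}\|G\|_{2}^{2},\qquad\#(Z_{\tau}\cap B_{\tau}(z,\rho))\lesssim L^{n+8}\rho\quad(1\leq\rho\leq4^{l}).
\]
Let $X$ be the set of $(\theta,w)$ that lie in $E_{I'}$ for at least two children. Let $(\theta,w)\in X$, and let $\tau\in\D_{i}$ contain $\theta$. By \eqref{eq:gap}, $w$ lies in the set $X_{\theta}$ of Proposition \ref{prop:inc}, applied to $Z_{\tau}$ with $H=CL^{n+8}$. Hence $|X|\lesssim L^{C}2^{-\delta l}\|G\|_{2}^{2}$, with an exponent $C$ depending only on $n$. For $\eta$ small and $K$ large,
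\begin{equation}\label{eq:energy}
\sum_{I'}\|f_{I'}\|_{2}^{2}\leq\sum_{I'}\|G\|_{L^{2}(E_{I'})}^{2}\leq\|G\|_{2}^{2}+4L^{4}|X|\leq(1+L^{-1})\|f_{I}\|_{2}^{2}.
\end{equation}
Iterating \eqref{eq:onestep} and \eqref{eq:energy}, and using \eqref{eq:sumL}, concludes the proof.
\end{proof}

In the lower half of the scales the gains $L_{\nu}$ decrease, and they could not absorb the growth in \eqref{eq:invariant}. There we leave the function unchanged, and follow the energy of the packets through a fixed set.

\begin{lemma}\label{lem:lower}
Let $I_{1}\in\I_{\nu_{1}}$. Let $h\in L^{2}(\Rn)$ satisfy $\|W_{i,t}Ph\|_{\infty}\lesssim2^{4\eta i}$ for $0\leq i\leq j_{\nu_{1}}$ and $t\in I_{1}\cap\Ca$. Let $Y\subseteq\Rn\times(I_{1}\cap\Ca)$ be finite, with
\begin{equation}\label{eq:frostman}
\#(Y\cap B(z,\rho))\leq2^{\eta k}\rho^{1+\eta}\qquad(z\in\R^{n+1},\ 1\leq\rho\leq2^{J}).
\end{equation}
For $\nu_{1}\leq\nu\leq\nu_{2}$ and $I\in\I_{\nu}$, let $Y_{I}:=Y\cap(\Rn\times I)$. Put $e_{I}:=0$ if $Y_{I}=\emptyset$. Otherwise choose $t_{I}\in I\cap\Ca$ and put
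\[
e_{I}:=\|W_{j_{\nu},t_{I}}Ph\|_{L^{2}(N(Q,Y_{I},L_{\nu}))}^{2}.
\]
Then $\sum_{I\in\I_{\nu_{2}}}e_{I}\leq\|h\|_{2}^{2}+C2^{-\eta k}\#Y$.
\end{lemma}

\begin{proof}
Let $\nu_{1}\leq\nu<\nu_{2}$ and $I\in\I_{\nu}$, with $Y_{I}\neq\emptyset$. Write $j=j_{\nu}\in(k,J/2]$, $L=L_{\nu}=2^{\eta j}$ and $G=W_{j,t_{I}}Ph$. Then $Ph=W_{j,t_{I}}^{*}G$ and $\|G\|_{\infty}\lesssim L^{4}$, and $G_{\theta}=0$ unless $\theta\subseteq7Q$.

For a child $I'$, put $E_{I'}:=N(Q,Y_{I'},L)\subseteq\Omega_{j,t_{I}}$. The ratio $L/L_{\nu+1}\geq2^{\eta^{2}k}$ is large, and $|\cdot|_{\theta}\lesssim|\cdot|_{\sigma}$ for $\theta\subseteq7\sigma$. So Lemma \ref{lem:packets}(2) applies, with $L/2$ in place of $L$, to the set $E$ defining $e_{I'}$ and to $E'=E_{I'}$. Both sets have measure $O(L^{n}\#Y_{I'})$. Squaring, and taking $M$ large, gives
\[
e_{I'}\leq\|G\|_{L^{2}(E_{I'})}^{2}+L^{-1}\#Y_{I'}.
\]
For $\rho\leq4^{j}\leq2^{J}$, the right-hand side of \eqref{eq:frostman} is at most $L^{3}\rho$. Apply Proposition \ref{prop:inc} to $Y_{I}$ and each unit cube in $7Q$, with $H=CL^{3}$. By \eqref{eq:gap}, the points lying in at least two of the sets $E_{I'}$ have measure $O(L^{3C_{0}}2^{-\delta j}\#Y_{I})$. Hence, for $\eta$ small and $K$ large,
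\[
\sum_{I'}e_{I'}\leq e_{I}+\big(CL^{10+3C_{0}}2^{-\delta j}+L^{-1}\big)\#Y_{I}\leq e_{I}+2L^{-1}\#Y_{I}.
\]
Now sum over $I$ and $\nu$, and use \eqref{eq:sumL} and $e_{I_{1}}\leq\|h\|_{2}^{2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level}]
Put $f:=W_{J,0}^{*}G$. Since $|W_{Q}Pf|\lesssim1$ on $\Rn\times[0,4^{J}]$, we may assume $\alpha\leq1/2$. Let $k:=\lceil K\log_{2}(1/\alpha)\rceil$, so that
\begin{equation}\label{eq:k}
k\geq K,\qquad2^{-k}\leq\alpha^{K},\qquad2^{k}\leq2\alpha^{-K}.
\end{equation}
Let $\alpha':=c\alpha/\log(1/\alpha)$ for a small constant $c$. As $p>p_{*}$, it suffices to prove
\begin{equation}\label{eq:goal}
(\alpha')^{p_{*}}\#Z\lesssim2^{\veps k}\|G\|_{p_{*}}^{p_{*}}
\end{equation}
for every $\veps>0$. If $k>J/4$, this follows from Lemma \ref{lem:packets}(3). So let $k\leq J/4$.

\emph{The set $Z$ satisfies \eqref{eq:frostman}.} Given $B(z,\rho)$, choose $j\leq J$ with $2^{j-1}<\rho\leq2^{j}$, and let $t$ be the point of $[0,4^{J}]$ nearest to $t(z)$. We have $\|W_{j,t}f\|_{\infty}\lesssim1$ and $Pf=PW_{j,t}^{*}W_{j,t}f$. By the proof of Lemma \ref{lem:packets}(4), $N(Q,B(z,\rho),L)$ has measure $O(L^{n}\rho)$. Corollary \ref{cor:peaks} with $L\eqsim1/\alpha$ gives $\#(Z\cap B(z,\rho))\lesssim\alpha^{-p_{*}-n}\rho^{1+\eta}$. By \eqref{eq:k}, this suffices for large $K$.

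\emph{Splitting by amplitude.} Fix $t_{0}$ with $|t_{0}|\leq4^{J}$, and put $F:=W_{j_{0},t_{0}}f$. By Lemma \ref{lem:packets}, $\|F\|_{\infty}\lesssim1$ and $[F]\lesssim2^{\eta k/4}$. For dyadic $\beta$ let
\[
F_{\beta}:=F\ind_{\{\beta/2<|F|\leq\beta\}},\qquad f_{\beta}:=W_{j_{0},t_{0}}^{*}F_{\beta},
\]
so that $Pf=\sum_{\beta}Pf_{\beta}$. By Lemma \ref{lem:packets}(1), the terms with $\beta$ less than a small multiple of $\alpha$ together contribute at most $\alpha/2$ to $W_{Q}Pf$ on $\Rn\times\Ca(t_{0})$. There remain $O(\log(1/\alpha))$ values, all with $\alpha\lesssim\beta\lesssim1$. So each $z\in Z$ with $t(z)\in\Ca(t_{0})$ belongs, for one of these values, to
\[
Z_{\beta}:=\{z\in Z\mid t(z)\in\Ca(t_{0}),\ |W_{Q}Pf_{\beta}(z)|\geq2\alpha'\}.
\]

\emph{Crossing the scales.} Fix $\beta$ with $Z_{\beta}\neq\emptyset$. By Lemma \ref{lem:packets}(4), $[W_{j_{0},t_{0}}f_{\beta}]\lesssim2^{\eta k/2}$. So Lemma \ref{lem:upper} applies to $f_{\beta}$ and yields functions $f_{I}$, $I\in\I_{\nu_{1}}$. By \eqref{eq:k}, the error in \eqref{eq:close} is at most $\alpha'\lesssim\beta$. Therefore $|W_{Q}Pf_{I}|\geq\alpha'$ on $Z_{\beta}\cap(\Rn\times I)$, and Lemma \ref{lem:packets}(1) for $f_{\beta}$ gives
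\[
\|W_{i,t}Pf_{I}\|_{\infty}\lesssim\beta\qquad(0\leq i\leq J/4,\ t\in I\cap\Ca).
\]
Together with \eqref{eq:crude}, this allows us to apply Lemma \ref{lem:lower} to $h=f_{I}$ and $Y=Z_{\beta}\cap(\Rn\times I)$. On each interval of $\I_{\nu_{2}}$ we then use Corollary \ref{cor:peaks}, noting that $j_{\nu_{2}}\leq k\leq J/4$ and that $L_{\nu_{2}}\geq2^{\eta k/2}$ is much larger than $1/\alpha'$. Summing over all intervals, we obtain
\[
(\alpha')^{p_{*}}\#Z_{\beta}\lesssim2^{\veps k}\beta^{p_{*}-2}\big(\|F_{\beta}\|_{2}^{2}+2^{-\eta k}\#Z_{\beta}\big).
\]
If the second term in brackets were the larger one, then the choice $\veps=\eta/2$ would give $(\alpha')^{p_{*}}\lesssim\alpha^{\eta K/2}$, which is false for large $K$. So the first term dominates, and $(\alpha')^{p_{*}}\#Z_{\beta}\lesssim2^{\veps k}\|F_{\beta}\|_{p_{*}}^{p_{*}}$ for every $\veps>0$.

\emph{Averaging.} Summation over $\beta$ gives
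\[
(\alpha')^{p_{*}}\#\{z\in Z\mid t(z)\in\Ca(t_{0})\}\lesssim2^{\veps k}\|W_{j_{0},t_{0}}f\|_{p_{*}}^{p_{*}}.
\]
Integrate over $|t_{0}|\leq4^{J}$ with respect to $4^{-j_{0}}\mathrm{d}t_{0}$. Since $\Ca(t_{0})=t_{0}+\Ca(0)$, each point of $Z$ is counted with weight at least $1/2$. Lemma \ref{lem:packets}(3), with $j-i=J-j_{0}=k$, now yields \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec} for $p>p_{*}$]
Apply Proposition \ref{prop:level} to indicator functions $G$ and to maximal $1$-separated subsets of the level sets. It shows that $W_{Q}PW_{J,0}^{*}$, as a map into functions on $\Rn\times[0,4^{J}]$, has restricted weak type $(p,p)$ for all $p>p_{*}$, uniformly in $J$. By the Marcinkiewicz theorem it has strong type $(p,p)$ in the same range. Using \eqref{eq:WW} and a translation in time, we get
\begin{equation}\label{eq:strong}
\|W_{Q}Pf\|_{L^{p}(\Rn\times[t,t+4^{J}])}\lesssim\|W_{J,t}f\|_{p}.
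\end{equation}
By rescaling, $Q$ may be replaced here, and in the definition of $P$, by any cube in $\D_{0}$.

Let $f=\sum_{\theta\in\D_{J}(Q)}f_{\theta}$, where $f_{\theta}$ is a Schwartz function with spectrum in the set $\{\kappa^{-1}\leq\xi_{0}\leq\kappa,\ \xi'/\xi_{0}\in\kappa\theta\}$. Then $e^{it\phi(D)}f$ is a sum of $O(1)$ functions as on the left of \eqref{eq:strong}. By \eqref{eq:kernel}, and since $|\theta|^{2-p}=4^{J(pd(p)+1)}$,
\begin{equation}\label{eq:waves}
\int_{t}^{t+4^{J}}\|e^{it'\phi(D)}f\|_{p}^{p}\ud t'\lesssim\|W_{J,t}f\|_{p}^{p}\lesssim(1+4^{-J}|t|)^{C}4^{J(pd(p)+1)}\sum_{\theta}\|f_{\theta}\|_{p}^{p}.
\end{equation}

Now let $(u_{\theta})$ be adapted. After enlarging $\kappa$, we may assume by approximation that the $u_{\theta}$ are Schwartz functions. On their spectra, $|\zeta_{n}-\phi(\zeta_{0},\zeta')|\leq\kappa^{2}4^{-J}$. So if $g$ is a Schwartz function with $\widehat{g}=1$ on $[-\kappa^{2},\kappa^{2}]$, then
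\[
u_{Q}(\cdot,t)=\int_{\R}4^{-J}g(4^{-J}t')\,e^{it'\phi(D)}u_{Q}(\cdot,t-t')\ud t'.
\]
By H\"older's inequality and \eqref{eq:waves},
\[
\|u_{Q}\|_{p}^{p}\lesssim\iint4^{-J}|g(4^{-J}t')|\,\|e^{it'\phi(D)}u_{Q}(\cdot,t)\|_{p}^{p}\ud t'\ud t\lesssim4^{Jpd(p)}\sum_{\theta}\|u_{\theta}\|_{p}^{p}.\qedhere
\]
\end{proof}

\subsection{Main result}

No regularity is left over to sum the dyadic frequencies by the triangle inequality. The gain in Lemma \ref{lem:whitney} takes its place.

\begin{proof}[Proof of Theorem \ref{thm:main} for $p\neq p_{*}$]
Let $s:=d(p)-s(p)\geq0$. By density we may assume that $\widehat{f}\in C^{\infty}_{c}(\Rn)$ and $\|f\|_{\Hps}=1$. Bounded frequencies are handled by \eqref{eq:embed} and \eqref{eq:group}. Put
\begin{equation}\label{eq:Xi}
\Xi(\rho,\w):=\rho(1-|\w|^{2},2\w),\qquad\text{so that}\quad|\Xi(\rho,\w)|=\rho(1+|\w|^{2}).
\end{equation}
The hypotheses of Lemma \ref{lem:hardy} are rotation invariant. So, after a finite angular decomposition, it suffices to bound $\|\sum_{J\geq J_{0}}U_{J}\|_{L^{p}(\R^{n+1})}$, where
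\[
U_{J}(x,t):=g(t)\psi(4^{-J}D)e^{it\sqrt{-\Delta}}f(x).
\]
Here $\psi$ is smooth with compact support in $\Xi((0,\infty)\times(0,1)^{n-1})$, $J_{0}$ is a large constant, and $g$ is a band-limited Schwartz function with $|g|\geq1$ on $[0,1]$.

Write $U_{J}=\sum_{\theta\in\D_{J}(Q)}u_{\theta}$, by inserting the multipliers $\Xi(\rho,\w)\mapsto\gamma_{\theta}(\w)^{2}$. Put $a_{J}:=4^{Jd(p)}(\sum_{\theta\in\D_{J}(Q)}\|u_{\theta}\|_{p}^{p})^{1/p}$ and $r:=p/2$. Applying Lemma \ref{lem:hardy} at each time, and then \eqref{eq:group}, we get
\begin{equation}\label{eq:data}
\sum_{J}a_{J}^{p}\lesssim1,\qquad\Big\|\sum_{J}\sum_{\theta\in\D_{J}(Q)}|u_{\theta}|^{2}\Big\|_{r}\lesssim1.
\end{equation}

The linear map $(\xi,\sigma)\mapsto\frac12(\sigma+\xi_{1},\xi_{2},\dots,\xi_{n},\sigma-\xi_{1})$ sends $(\Xi,|\Xi|)$ to $\rho(1,\w,|\w|^{2})$. Hence it sends the spectrum of $u_{\theta}$ into $4^{J}\Gamma_{\theta}^{\kappa}$, for a fixed $\kappa$, and our earlier results apply after a linear change of variables. Since $s(p)\leq d(p)$, Theorem \ref{thm:dec} and rescaling give $A_{j}\lesssim a_{J}$ for all $j\leq J$.

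By Lemma \ref{lem:whitney}, with $k=0$ and $\mu_{Q}=\delta_{0}$, we have $|U_{J}|^{2}=R_{J}+V_{J}$ with $|R_{J}|\lesssim\sum_{\theta\in\D_{J}(Q)}|u_{\theta}|^{2}$. Here $V_{J}$ is a sum over $j\geq1$ of terms with $L^{r}$ norm $O(2^{-cj}a_{J}^{2})$ and spectrum in $\{2^{2J-j}\lesssim|\zeta|\lesssim2^{2J}\}$. Let $\Delta_{l}$ be the Littlewood--Paley projection to frequency $2^{l}$ in $\R^{n+1}$. Then
\[
V_{J}=\sum_{l\geq-C}V_{J,l},\qquad V_{J,l}:=\Delta_{2J-l}V_{J},\qquad\|V_{J,l}\|_{r}\lesssim2^{-cl}a_{J}^{2}.
\]

Let $S:=\|\sum_{J}|U_{J}|^{2}\|_{r}$, which is finite. For fixed $l$, \eqref{eq:data} gives $\|(V_{J,l})_{J}\|_{L^{r}(\ell^{r})}\lesssim2^{-cl}$. Duality and the Hardy--Littlewood maximal theorem on $L^{r'}$ give
\[
\|(V_{J,l})_{J}\|_{L^{r}(\ell^{1})}\lesssim\Big\|\sum_{J}|V_{J}|\Big\|_{r}\lesssim S+1.
\]
With $\vartheta:=\min(1,r'/2)$, the Littlewood--Paley and H\"older inequalities now yield
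\[
\Big\|\sum_{J}V_{J,l}\Big\|_{r}\lesssim\|(V_{J,l})_{J}\|_{L^{r}(\ell^{2})}\lesssim2^{-c\vartheta l}(S+1)^{1-\vartheta}.
\]
Summing over $l$, and using \eqref{eq:data} for the $R_{J}$, we find $S\lesssim1+(S+1)^{1-\vartheta}$. So $S\lesssim1$. Finally, $\|\sum_{J}U_{J}\|_{p}^{2}\lesssim S$ by the Littlewood--Paley inequality.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

It remains to exclude $p=p_{*}$, where $d(p)-s(p)=0$. We place Bourgain's example for the periodic Schr\"odinger equation \cite{Bourgain} on the light cone.

\begin{proposition}\label{prop:sharp}
Let $p=p_{*}$. For every large integer $N$ there is a Schwartz function $f\neq0$, with spectrum in $\{|\xi|\eqsim N^{2}\}$, such that
\[
\int_{0}^{1}\|e^{it\sqrt{-\Delta}}f\|_{p}^{p}\ud t\gtrsim\log N\,\|f\|_{\HT^{0,p}_{FIO}(\Rn)}^{p}.
\]
\end{proposition}

\begin{proof}
Write $e(x):=e^{2\pi ix}$. For $m\in\{1,\dots,N\}^{n-1}$ let
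\[
\xi_{m}:=\Xi(N^{2},m/N)=(N^{2}-|m|^{2},2Nm)\in\mathbb{Z}^{n}.
\]
By \eqref{eq:Xi}, $|\xi_{m}|=N^{2}+|m|^{2}$, and the directions $\hat\xi_{m}$ are $c/N$-separated. Fix a Schwartz function $\psi\neq0$ with spectrum in $B(0,1)$. For $L\geq1$, put $\psi_{L}:=\psi(\cdot/L)$ and $f(x):=\psi_{L}(x)\sum_{m}e(\xi_{m}\cdot x)$.

The support of each $\ph_{\nu}$ meets $O(1)$ of the balls $B(2\pi\xi_{m},2)$, and on these balls $\ph_{\nu}$ and its derivatives are $O(N^{(n-1)/2})$. Since $(n-1)p/2=n+1$,
\begin{equation}\label{eq:upperf}
\|f\|_{\HT^{0,p}_{FIO}(\Rn)}^{p}\lesssim N^{n+1}\|\psi_{L}\|_{p}^{p}.
\end{equation}
Let $L\to\infty$, with $N$ fixed. Then $e^{it\sqrt{-\Delta}}f$ differs from $\psi_{L}(x)\sum_{m}e(\xi_{m}\cdot x+t|\xi_{m}|)$ by $o(\|\psi_{L}\|_{p})$ in $L^{p}(\Rn)$, uniformly for $t\in[0,1]$. By periodicity, and the substitution $y=2N(x_{2},\dots,x_{n})$, $v=t-x_{1}$,
\[
\|\psi_{L}\|_{p}^{-p}\int_{0}^{1}\|e^{it\sqrt{-\Delta}}f\|_{p}^{p}\ud t\longrightarrow\mathcal{J}:=\int_{(\R/\mathbb{Z})^{n}}\Big|\sum_{m}e(m\cdot y+|m|^{2}v)\Big|^{p}\ud y\ud v.
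\]

Let $q\leq N^{1/2}$ be odd, let $a$ be a reduced residue modulo $q$, and let $b\in\{1,\dots,q\}^{n-1}$. The sets
\[
|v-a/q|\leq cN^{-2},\qquad|y-b/q|\leq cN^{-1}
\]
are pairwise disjoint and have measure $\eqsim N^{-n-1}$. On such a set, the sum over $m$ is a product of $n-1$ one-dimensional sums. Splitting into residue classes modulo $q$, the $i$-th factor equals
\[
\frac1q\sum_{h=1}^{q}e\Big(\frac{ah^{2}+b_{i}h}{q}\Big)\int_{0}^{N}e\big((y_{i}-\tfrac{b_{i}}{q})x+(v-\tfrac{a}{q})x^{2}\big)\ud x+O(q).
\]
The Gauss sum has modulus $q^{1/2}$. So for $c$ small and $N$ large, each factor has modulus $\gtrsim Nq^{-1/2}$. With $\ph(q)$ denoting Euler's function,
\[
\mathcal{J}\gtrsim\sum_{\substack{q\leq N^{1/2}\\ q\text{ odd}}}\ph(q)q^{n-1}N^{-n-1}(Nq^{-1/2})^{2(n+1)}=N^{n+1}\sum_{\substack{q\leq N^{1/2}\\ q\text{ odd}}}\frac{\ph(q)}{q^{2}}\gtrsim N^{n+1}\log N.
\]
Compare this with \eqref{eq:upperf}, for $L$ large.
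\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{remark}
The assumption $p\neq p_{*}$ entered the proof of the positive part of Theorem \ref{thm:main} only through Theorem \ref{thm:dec}. Hence Proposition \ref{prop:sharp} shows that the exponent $p_{*}$ has to be excluded from Theorem \ref{thm:dec} as well.
\end{remark}

\end{document}
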